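\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title[Stable blowup without symmetry]{On stable blowup without symmetry for the $\mathrm{SU}(2)$ Yang-Mills equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

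\begin{document}

\begin{abstract}
We show that in every space dimension $d\geq 7$ the hyperbolic Yang-Mills equation with gauge group $\mathrm{SU}(2)$ blows up in finite time for an open set of smooth, finite energy data. No symmetry is imposed on the data. The stable singularity is not self-similar. In the backward lightcone the solution concentrates a four-dimensional instanton at the universal scale $\sqrt{2/3}\,(T-t)|\log(T-t)|^{-1/2}$. The proof uses no numerical input.
\end{abstract}

\maketitle

\section{Introduction}

\noindent A singular solution is relevant for the dynamics only if it survives perturbations of the data. For energy-supercritical wave equations of geometric origin, this has mostly been verified for self-similar solutions, and inside the symmetry class in which they were found. Such a theorem does not say whether singularities form for an open set of \emph{all} data. For gauge fields the difference matters. Symmetry freezes parameters, like the orientation of an instanton, along which a solution might escape collapse.

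In this paper we settle the question for the gauge group $\mathrm{SU}(2)$ in all space dimensions $d\geq7$, and we determine the asymptotics of the singularity.

\subsection{The Yang-Mills equation}
We identify $\mathfrak{su}(2)$ with the imaginary quaternions $\Im\Hq$. For an $\Im\Hq$-valued one-form $A$ on Minkowski space $\R^{1,d}$, with signature $(-,+,\dots,+)$, set $D_\mu=\p_\mu+[A_\mu,\cdot\,]$ and $F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu+[A_\mu,A_\nu]$. The Yang-Mills equation reads
\begin{equation}\label{eq:YM}
E(A)_\nu:=-D^\mu F_{\mu\nu}=0 .
\end{equation}
We write $|F|^2=\sum_{\mu<\nu}|F_{\mu\nu}|^2$. Initial data consist of the spatial connection and the electric field, subject to the Gauss law. We use the standard local theory for smooth solutions: existence, uniqueness up to gauge in domains of dependence, and continuous dependence on the data in $H^s$ for large $s$.

Smooth solutions are global for $d=3$ \cite{EM}. In the energy-critical dimension $d=4$, singularities are tied to instantons \cite{OT}. Equivariant blowup by collapse of an instanton was derived formally by Bizo\'n, Ovchinnikov and Sigal \cite{BOS}, and constructed by Krieger, Schlag and Tataru \cite{KST} and by Rapha\"el and Rodnianski \cite{RR}, see also \cite{RS}. The solutions of \cite{RR} are stable within the equivariant class. For $d\geq5$ the equation is energy-supercritical, and for the gauge group $\mathrm{SO}(d)$ it has self-similar solutions \cite{CST,B02,BB,BGW}.

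\subsection{The stability problem}
Costin, Donninger, Glogi\'c and Huang \cite{CDGH} proved the mode stability of Bizo\'n's explicit self-similar solution in $d=5$. This completed Donninger's proof \cite{Don14} of its nonlinear stability. The result has since been extended to higher dimensions and beyond the lightcone \cite{G22,G24,DO}. All of these theorems concern equivariant perturbations. For wave maps, the symmetry assumption was recently removed by Donninger and Moscatelli \cite{DM}.

We use a different mechanism. Write
\[ (z,x)\in\R^{1,n}\times\Hq,\qquad z=(t,y),\qquad n=d-4 , \]
and place a thin instanton in each copy of $\Hq=\R^4$. Its size and orientation form a quaternion $q(z)$, and the field is singular where $q=0$. In Manton's adiabatic approximation \cite{Man,DHKM}, $q$ solves the free wave equation. A transversal zero of a map $\R^{1+n}\to\R^4$ is stable, and such zeros exist precisely if $n\geq3$. This suggests stable blowup for $d\geq7$.

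The adiabatic approximation cannot decide the matter. It has been justified for related models on time intervals that stay away from the singularity \cite{St,Sp}, but it is known to give the wrong law of collapse \cite{RS,RR}. In our setting all first derivatives of $q$ at its zero are neutral modes, and the corrections make them drift over infinitely many scales. One has to show that the instanton stays thin and that the zero stays transversal.

\subsection{The main result}

\begin{thm}\label{thm:main}
Let $d\geq7$. There exist smooth finite energy initial data for Eq.~\eqref{eq:YM}, an integer $s$, and an $H^s(\R^d)$-neighborhood $\mathcal U$ of these data with the following property. For all smooth data in $\mathcal U$ that satisfy the Gauss law, there are inertial coordinates $(t,y,x)\in\R\times\R^{d-4}\times\R^4$, with origin in the future of the initial slice, such that the solution is smooth in the backward lightcone of the origin, with the vertex removed, and
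\begin{equation}\label{eq:main}
\lim_{t\to0-}\ \sup_{|x|^2+|y|^2\leq t^2}\left|\lambda(t)^2|F(t,y,x)|-\frac{2\sqrt6}{(1+|x|^2/\lambda(t)^2)^2}\right|=0 ,
\end{equation}
where
\[ \lambda(t)=\sqrt{\frac23}\,\frac{|t|}{\sqrt{\big|\log|t|\big|}} . \]
In particular, every such solution blows up in finite time.
\end{thm}

The profile in Eq.~\eqref{eq:main} is the curvature of the instanton of \cite{BPST}, and the rate is the one found in \cite{BOS,RR} for equivariant fields in $d=4$. Thus three additional dimensions make this collapse stable under arbitrary small perturbations. We know of no earlier open set of blowup data for $\mathrm{SU}(2)$ without symmetry. By scaling, the data may be taken to have arbitrarily small energy. The blowup statement carries over to every compact group whose Lie algebra has $\mathfrak{su}(2)$ as an ideal, since the equations then decouple.

The theorem says nothing about $d=5,6$, where the heuristic above predicts that this collapse has codimension $7-d$. We also make no claim about the solution far outside the lightcone.

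Singularities that concentrate a lower-dimensional bubble have been constructed for heat equations \cite{CMR,dPMWZ}. Radial type II blowup for supercritical wave equations is treated in \cite{Col}. Our proof does not use these works or \cite{RR}, and it has three parts.

In Section~\ref{sec:app} we compute the first correction to the adiabatic motion. It makes the temporal slope of $q$ decay like $\tau^{-1/2}$ and the spatial slopes like $\tau^{-5/6}$, where $\tau=|\log|t||$. In Section~\ref{sec:lin} we prove estimates for the linearized equation that are uniform in the thickness of the instanton. In Section~\ref{sec:it} we let the thickness tend to zero. The nonself-adjoint stability problem then decouples into two free wave equations, and a compactness argument yields an improvement from one scale to the next. That argument is modeled on De Giorgi's improvement of flatness, combined with a two-norm inequality of Lasota-Yorke type.

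\section{Construction of an approximate solution}\label{sec:app}

\noindent The indices $i,j$ refer to $x$, the indices $\alpha,\beta$ to $z$, and $\sigma,\tau,\upsilon$ to $q$. We set $\Box=\p_t^2-\Delta_y$ and $\nabla=\nabla_x$. The brackets $\ip{\cdot}{\cdot}$ denote the positive $L^2(\R^4_x)$ inner product, and $e_0=1,e_1,e_2,e_3$ is the standard basis of $\Hq$. We fix $\kappa=\frac1{20}$ and a radial cutoff $\zeta(x)$ that equals $1$ near $0$ and is supported in $|x|\leq1$.

\subsection{Interlude on the instanton}
For $(x,q)\in\Hq\times(\Hq\setminus\{0\})$ let $r=|x|$, $\lambda=|q|$, $\rho=\sqrt{r^2+\lambda^2}$ and $\ell=(\rho/\lambda)^\kappa$. The centered instantons, together with their dependence on $q$, are described by the connection
\begin{equation}\label{eq:inst}
\bA=\frac{\Im(x\,d\bar x)+x\,\xi\,\bar x}{\rho^2},\qquad \xi=\frac{\Im(\bar q\,dq)}{\lambda^2},
\end{equation}
on this eight-dimensional space. For $r\geq\lambda$ we also use the \emph{singular gauge}. It is reached by the gauge transformation $x\bar q/(r\lambda)$, and in it
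\begin{equation}\label{eq:sing}
\bA=\frac{q\,\omega\,\bar q+\Im(q\,d\bar q)}{\rho^2},\qquad \omega=\frac{\Im(\bar x\,dx)}{r^2}.
\end{equation}
The form \eqref{eq:inst} is invariant under scaling, under $x\mapsto-x$, and under $q\mapsto kq$ and $(x,q)\mapsto(xk,qk)$ for unit quaternions $k$.

In this subsection, $f=\cO(w)$ means that $f$ and all its derivatives with respect to $\lambda\p_q$ and $\rho\nabla$ are bounded by multiples of $w$. The curvature satisfies
\[ \bF_{ij}=\cO(\lambda^2\rho^{-4}),\qquad \bF_{\sigma j}=\cO(\lambda\rho^{-3}),\qquad \bF_{\sigma\tau}=\cO(\rho^{-2}), \]
and $\sum_{i<j}|\bF_{ij}|^2=24\lambda^4\rho^{-8}$. For $c=(X,p)\in\Hq^2$ we define the \emph{zero mode}
\[ (Zc)_j=X^i\bF_{ij}+p^\sigma\bF_{\sigma j}. \]
Direct computation gives
\begin{equation}\label{eq:Z}
D_j(Zc)_j=0,\qquad \ip{Zc}{Zc}=2\pi^2|X|^2+4\pi^2|p|^2 .
\end{equation}
For the orientation modes, the first identity amounts to $D_jD_j(xv\bar x/\rho^2)=0$ for $v\in\Im\Hq$. Let $W$ be $\zeta(x/\lambda)Z$, normalized so that $\ip{Zc}{W}=c$.

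On one-forms $b=(b_j,b_\alpha)$ we define, with the covariant derivatives of $\bA$,
\[ (\cL b)_j=-D_iD_ib_j+2[\bF_{ij},b_i],\qquad (\cL b)_\alpha=-D_iD_ib_\alpha . \]
The zero modes are regarded as one-forms with vanishing $z$-components.

\begin{lem}\label{lem:L}
The operator $\cL$ is nonnegative, its kernel in $\dot H^1(\R^4)$ consists of the zero modes, and
\begin{equation}\label{eq:coer}
\|\nabla u\|^2\lesssim\ip{\cL u}{u}+\lambda^{-2}|\ip uW|^2 .
\end{equation}
Furthermore, $\cL$ has no nonzero eigenvalue in $L^2(\R^4)$.
\end{lem}

\begin{proof}
On the $z$-components, $\cL$ is coercive by the diamagnetic and Hardy inequalities. On the $x$-components it is the square of the deformation operator $(\sqrt2\,d_A^+,d_A^*)$ of the instanton, for the appropriate orientation. It is classical that the $L^2$ kernel of this operator is eight-dimensional, see \cite{AHS} and \cite[Section II]{DHKM}. An $\dot H^1$ element of the kernel has the form $\mathrm{const}\cdot r^{-2}+O(r^{-3}\log r)$ in the singular gauge. The first-order system forces the constant to vanish, so the element lies in $L^2$. Eq.~\eqref{eq:coer} follows because the curvature term is a compact perturbation of $\|Du\|^2\simeq\|\nabla u\|^2$.

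Now let $\cL u=\gamma u$ with $\gamma>0$. In the singular gauge, $\cL=-\Delta+O(r^{-3})\nabla+O(r^{-4})$, and $\cL$ commutes with the rotations $x\mapsto kx$. On each isotypic component of this action, $v=r^{3/2}u$ solves a finite system of ODEs with $|v''+\gamma v|\lesssim r^{-2}(|v|+|v'|)$ for large $r$. Hence $|v'|^2+\gamma|v|^2$ has a positive limit unless $v=0$. This is incompatible with $u\in L^2$.
\end{proof}

For a constant symmetric matrix $G=(G^{\sigma\tau})$ consider the operator
\[ \bE^G_M=-D_iF_{iM}-G^{\sigma\tau}D_\sigma F_{\tau M},\qquad M\in\{j,\upsilon\}, \]
on connections in the variables $(x,q)$. If $q(z)$ is affine and $G=\p^\alpha q\otimes\p_\alpha q$, then $\bE^G$ pulls back to the Yang-Mills operator $E$.

\begin{lem}\label{lem:corr}
There is a smooth one-form $\ba=\ba[G]$, linear in $G$ and equivariant under the symmetries of $\bA$, such that
\[ \ba_j=\cO(|G|\rho^{-1}),\qquad \ba_\sigma=\cO(|G|\lambda\rho^{-2}\ell) \]
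and, for $|G|\leq1$,
\begin{equation}\label{eq:EG}
\bE^G_j(\bA+\ba)=\cO(|G|^2\rho^{-3}\ell),\qquad \bE^G_\sigma(\bA+\ba)=\cO(|G|^2\lambda^{-1}\rho^{-2}\ell).
\end{equation}
In the singular gauge, for $r\geq\lambda$,
\begin{equation}\label{eq:far}
\ba_j=\tfrac12\mathbf m_j+\cO(|G|\lambda^2\rho^{-3}\ell),\qquad \mathbf m=G^{\sigma\tau}e_\sigma\,\omega\,\bar e_\tau .
\end{equation}
\end{lem}

\begin{proof}
The expression $\bE^G(\bA+\ba)$ is a polynomial in $G$. Its constant term vanishes by Eq.~\eqref{eq:Z} and the instanton equation. Its linear term vanishes if
\begin{gather}
(\cL\ba)_j=S_j:=G^{\sigma\tau}D_\sigma\bF_{\tau j},\qquad D_j\ba_j=0,\label{eq:c1}\\
-D_jD_j\ba_\sigma=G^{\tau\upsilon}D_\tau\bF_{\upsilon\sigma}-2[\bF_{j\sigma},\ba_j].\label{eq:c2}
\end{gather}
By the symmetries it suffices to solve these equations at $q=1$.

We claim that $\ip SZ=0$. For the translation modes this follows from parity in $x$. The tensor $\ip{D_\sigma\bF_{\tau j}}{\bF_{\upsilon j}}$ is symmetric in $\sigma,\tau$, by the Bianchi identity and $D_j\bF_{\upsilon j}=0$. It is antisymmetric in $\tau,\upsilon$, because the metric in Eq.~\eqref{eq:Z} is constant. Hence it vanishes, which proves the claim.

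From Eq.~\eqref{eq:sing} we find $S=2r^{-2}\mathbf m+O(r^{-5})$, and $-\Delta\mathbf m_j=4r^{-2}\mathbf m_j$. Thus $S-\cL((1-\zeta)\mathbf m/2)$ is $O(r^{-5})$ and orthogonal to $Z$. By Lemma~\ref{lem:L} it equals $\cL a'$ for a unique $a'\in\dot H^1$ with $\ip{a'}W=0$. Elliptic estimates on dyadic annuli give $a'=O(r^{-1})$ and then $\Delta a'=O(r^{-5})$. The components of $a'$ are odd in $x$, so $a'=O(r^{-3}\log r)$, with the corresponding bounds for derivatives. We set $\ba_j=(1-\zeta)\mathbf m_j/2+a'_j$. The symmetry of $G$ gives $D_jS_j=0$. Therefore $D_iD_i(D_j\ba_j)=0$, and $D_j\ba_j=0$ by the maximum principle.

The right-hand side of Eq.~\eqref{eq:c2} is $O(r^{-4})$, because the leading term of $\bF_{\upsilon\sigma}$ in the singular gauge does not depend on $q$. So Eq.~\eqref{eq:c2} has a unique solution in $\dot H^1$, and it is $O(r^{-2}\log r)$.

Since $\mathbf m$ does not depend on $q$, adding $\ba$ changes $\bF_{ij}$, $\bF_{\sigma j}$ and $\bF_{\sigma\tau}$ by $\cO(|G|\rho^{-2})$, $\cO(|G|\lambda\rho^{-3}\ell)$ and $\cO(|G|\rho^{-2}\ell)$, respectively. Inserting these bounds in the terms of order at least two yields Eq.~\eqref{eq:EG}.
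\end{proof}

Let $\bE^{(2)}$ be the part of $\bE^G(\bA+\ba)$ that is quadratic in $G$. By parity it is orthogonal to the translation modes. We define the \emph{force} $N(q,G)\in\Hq$ by
\[ \int_{\R^4}\bE^{(2)}_j\cdot\bF_{\sigma j}\,dx=-4\pi^2N_\sigma(q,G). \]
It is quadratic in $G$, and smooth and homogeneous of degree $-1$ in $q$.

\begin{lem}\label{lem:N}
For $q_0>0$ and $v\in\Im\Hq$ with $|v|\leq q_0$,
\[ N(q_0+v,-e_0\otimes e_0)=\frac3{4q_0}-\frac{5v}{4q_0^2}+O\Big(\frac{|v|^2}{q_0^3}\Big). \]
\end{lem}

The proof is given in the Appendix.

\subsection{The slowly varying instanton}
From now on $\eps>0$ is small, and we work in the box
\[ \mathcal B=\{-7\leq t\leq-\tfrac12,\ |x|\leq100,\ |y|\leq100\}. \]
We redefine $\rho=\sqrt{r^2+\eps^2}$ and $\ell=(\rho/\eps)^\kappa$. The notation $\cO$ now refers to derivatives with respect to $\p_z$ and $\rho\nabla$, with constants independent of $\eps$. We call $q(z)$ \emph{admissible} if
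\[ q=-\eps t+\cO(\eps^{3/2}),\qquad \p_z^2q=\cO(\eps^3). \]
Then $\lambda\simeq\eps$. We define $B=B[q]$ as the pullback of $\bA+\ba[G(z)]$ under $(z,x)\mapsto(x,q(z))$, where $G(z)=\p^\alpha q\otimes\p_\alpha q=\cO(\eps^2)$. This construction is covariant under scaling and under Poincar\'e transformations of $z$, and $B[kq]=B[q]$ for unit quaternions $k$. We have
\begin{equation}\label{eq:Bb}
\begin{gathered}
B_j-\bA_j=\cO(\eps^2\rho^{-1}),\qquad B_\alpha=\cO(\eps^{1/2}),\\
F_{\alpha j}=\cO(\eps^2\rho^{-3}),\qquad F_{ij}-\bF_{ij},\ F_{\alpha\beta}=\cO(\eps^2\rho^{-2}).
\end{gathered}
\end{equation}

For a region $U\subset\mathcal B$ we set
\[ \|b\|_{k,U}=\sum_{|\alpha|+|\beta|\leq k}\big\|\rho^{|\beta|}\p_z^\alpha\p_x^\beta b\big\|_{L^2(U)}, \]
and we omit $U$ if $U=\mathcal B$. The metric $dz^2+\rho^{-2}dx^2$ has uniformly bounded geometry. Hence, on the fixed Lipschitz regions used below, interpolation inequalities hold uniformly in $\eps$, and for $k>(d+1)/2$
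\begin{equation}\label{eq:sob}
\|b\|_{L^\infty}\lesssim\eps^{-2}\|b\|_k,\quad \|bb'\|_k\lesssim\eps^{-2}\|b\|_k\|b'\|_k,\quad \|D_Bb\|_{k-1}\lesssim\eps^{-1}\|b\|_k .
\end{equation}
An integer $m\geq d+4$ will be fixed in Section~\ref{sec:it}. Source terms are measured by
\[ \|f\|_*=\inf_{f=f_1+f_2}\Big(\|f_1\|_{m-1}+\|\rho f_2\|_m+\|\ip{\zeta f_2}{Z}\|_{H^{m-1}_z}\Big). \]
Thus a source that is concentrated at $r\simeq\eps$ gains a factor $\eps$, except for its projection on the zero modes.

Lemma~\ref{lem:N} suggests the choice
\begin{equation}\label{eq:q}
q_{\eps,H}=-\eps t\big(1+\tfrac34\eps^2\log|t|\big)+\big(1+\tfrac54\eps^2\log|t|\big)Hy ,
\end{equation}
where $H:\R^n\to\Im\Hq$ is linear and $|H|\lesssim\eps^{5/3}$.

\begin{lem}\label{lem:err}
For admissible $q$ we have $E(B)_j=\cO(\eps^4\rho^{-3}\ell)$ and $E(B)_\alpha=\cO(\eps^4\rho^{-2}\ell)$. For $q=q_{\eps,H}$ we have $\|E(B)\|_*\lesssim\eps^{4-\kappa}$.
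\end{lem}

\begin{proof}
The terms of $E(B)$ that contain only $q$ and $\p q$ add up to the pullback of $\bE^{G(z)}(\bA+\ba)$. The remaining terms contain higher derivatives of $q$. Those that come from $\bA$ are $Z(0,\Box q)$ in the $x$-components and have the form $\p q\,\p^2q\,\bF_{\sigma\tau}$ in the $z$-components. Those that involve $\ba$ are estimated by Lemma~\ref{lem:corr} and $\p G=\p q\,\p^2q$. This gives
\begin{equation}\label{eq:Eexp}
E(B)=\bE^{G(z)}(\bA+\ba)+Z(0,\Box q)+\cO(\eps|\p^2q|\rho^{-2}),
\end{equation}
where $|\p^2q|$ includes higher derivatives. The pointwise bounds follow from Eq.~\eqref{eq:EG}.

Let $f_2$ consist of the $x$-components of the first two terms in Eq.~\eqref{eq:Eexp}, and let $f_1$ be the rest. Then $\|f_1\|_{m-1}+\|\rho f_2\|_m\lesssim\eps^{4-\kappa}$ and
\[ \ip{\zeta f_2}Z=4\pi^2\big(0,\Box q-N(q,G)\big)+\cO(\eps^{5-\kappa}). \]
For $q=q_{\eps,H}$ we have $G=-\eps^2e_0\otimes e_0+\cO(\eps^{10/3})$. By Lemma~\ref{lem:N},
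\[ N(q,G)=\frac{3\eps^3}{4|t|}-\frac{5\eps^2Hy}{4t^2}+\cO(\eps^{13/3})=\Box q+\cO(\eps^{13/3}).\qedhere \]
\end{proof}

The linearization of $E$ at $B$ is $E'b=Pb+D_B(D_B\cdot b)$, where $D_B\cdot b=D_B^\mu b_\mu$ and
\[ (Pb)_\nu=-D_B^\mu D_{B,\mu}b_\nu+2[F_{\mu\nu},b^\mu]. \]
We need the perturbations that correspond to a change of the moduli. For $\phi=(X,p):\R^{1,n}\to\Hq^2$ let
\begin{gather*}
V=X^i\p_i-(x\cdot\p^\alpha X)\p_\alpha,\qquad \chi_p=p^\sigma(\bA+\ba)_\sigma,\\
\delta[\phi]=\iota_VF_B+\p_sB[q+sp]\big|_{s=0}-D_B\chi_p .
\end{gather*}
If $X$ is affine, then $V$ is a Killing field of $\R^{1,d}$.

\begin{lem}\label{lem:delta}
Let $q$ be admissible and $\phi=\cO(1)$. Then
\[ \delta[\phi]=Z\phi+\cO(\eps\rho^{-2}),\qquad D_B\cdot\delta[\phi]=\cO(\eps\rho^{-2}), \]
and $\|P\delta[\phi]-Z\Box\phi\|_*\lesssim\eps^{1-\kappa}$. Moreover,
\begin{equation}\label{eq:Dh}
h=\cO(\eps\rho^{-2})\quad\text{implies}\quad\|D_Bh\|_*\lesssim\eps^{1-\kappa}.
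\end{equation}
\end{lem}

\begin{proof}
For Eq.~\eqref{eq:Dh}, put the $z$-components of $D_Bh$ in $f_1$ and the $x$-components in $f_2$. An integration by parts and Eq.~\eqref{eq:Z} give $\ip{\zeta f_2}Z=\cO(\eps^2)$.

The $p$-part of $\delta[\phi]$ is the pullback of the contraction of $p$ with the curvature of $\bA+\ba$, plus $\ba[\p_sG]$, where $\p_sG=\cO(\eps)$. Together with Eq.~\eqref{eq:Bb} this shows
\[ \delta[\phi]_j=(Z\phi)_j+\cO(\eps\rho^{-1}),\qquad \delta[\phi]_\alpha=\cO(\eps\rho^{-2}). \]
The bound on the divergence then follows from Eq.~\eqref{eq:Z}. It remains to prove
\begin{equation}\label{eq:Edelta}
E'\delta[\phi]=Z\Box\phi+\cO(\eps\rho^{-2}).
\end{equation}

For the $p$-part, the left-hand side equals $\p_sE(B[q+sp])-[E(B),\chi_p]$, and $\chi_p=\cO(\eps^{-1})$. We differentiate Eq.~\eqref{eq:Eexp}. A derivative that falls on $q$ or $\p q$ costs a factor $\eps^{-1}$, and one that falls on $\p^2q$ replaces it by $\p^2p$. Since $\eps^3\rho^{-3}\ell\leq\eps^2\rho^{-2}$, we obtain Eq.~\eqref{eq:Edelta}.

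For the $X$-part we use the covariance of $E$ under diffeomorphisms. It shows that $E'\iota_VF$ is the covariant Lie derivative of $E(B)$ along $V$, which is $\cO(\eps^2\rho^{-2})$, minus the variation of $E(B)$ with respect to the metric. The deformation tensor of $V$ has only the components $-2x\cdot\p_\alpha\p_\beta X$. Hence the only contribution that involves $F_{ij}$ is $(\Box X^i)F_{ij}$. All others are $\cO(\eps^2\rho^{-3})$ by Eq.~\eqref{eq:Bb}.
\end{proof}

\section{Uniform estimates for the linearized problem}\label{sec:lin}

\noindent We decompose every one-form as
\[ b=Zc+u,\qquad c(z)=\ip bW,\qquad \ip uW=0 . \]
By $\p_z^k$ we mean the tensor of all ordered derivatives of order $k$.

\begin{prop}\label{prop:lin}
There is a constant $C_0$, depending only on $d$, with the following property. For every $m\geq d+4$ there is a $C$ such that, for sufficiently small $\eps$ and admissible $q$, every smooth solution of $Pb=g+f$ in $\mathcal B$ that vanishes near $t=-7$ and near the lateral boundary satisfies
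\begin{align}
\|b\|_m+\sum_{k<m}\|\nabla\p_z^ku\|_{L^2}&\leq C\big(\|\p_z^{m-1}g\|_{L^2}+\|g\|_{m-2}+\|f\|_*\big),\label{eq:lin1}\\
\|\p_z^mb\|_{L^2(t\leq-1)}&\leq C_0\|\p_z^{m-1}g\|_{L^2}+C\big(\|g\|_{m-2}+\|f\|_*\big).\label{eq:lin2}
\end{align}
\end{prop}

It is essential that $C_0$ does not depend on $m$. The reason it does not is that the instanton cannot trap waves, which we use in the following form.

\begin{lem}\label{lem:trap}
Let $q$ be constant and $\theta,M>0$. Suppose that $c$ and $u$ are compactly supported in $z\in\R^{1+n}$ and
\[ Z\Box c+\Box u+\cL u=g_0+\p^\alpha\tilde g_\alpha+g' . \]
Then, with $L^2$ norms over all of spacetime,
\begin{align*}
\lambda^{-1}\|u\|_{r\leq M\lambda}\leq{}&\theta\big(\|\p_zc\|+\|\p_zu\|+\|\nabla u\|\big)\\
&+C_{\theta,M}\big(\lambda^{-1}\|\ip uW\|+\lambda\|g_0\|+\|\tilde g\|+\|g'\|_{L^2_z\dot H^{-1}_x}\big).
\end{align*}
\end{lem}

\begin{proof}
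By scaling and symmetry we may take $q=1$. After a Fourier transform in $z$, it suffices to prove the estimate at each frequency $\Xi$, with a uniform constant. The operator $\Box$ becomes a real number $-\gamma$ with $|\gamma|\leq|\Xi|^2$.

If the estimate fails, there is a sequence with $\|u_k\|_{r\leq M}=1$ for which $|\Xi_k||c_k|$, $|\Xi_k|\|u_k\|$ and $\|\nabla u_k\|$ are bounded and the terms in the second line tend to zero. In particular, $\Xi_k$ is bounded. Along a subsequence, $\gamma_k\to\gamma$ and $u_k\rightharpoonup u$ in $\dot H^1$, where $u\neq0$ and $\ip uW=0$.

If $\gamma\neq0$, then $c_k$ and $\|u_k\|$ are bounded. The limit $Zc+u\in L^2$ satisfies $\cL(Zc+u)=\gamma(Zc+u)$, so it vanishes by Lemma~\ref{lem:L}. If $\gamma=0$, then $|\gamma_k|(|c_k|+\|u_k\|)\lesssim|\gamma_k|^{1/2}\to0$, and so $\cL u=0$. In both cases $u$ is a zero mode with $\ip uW=0$. Hence $u=0$, a contradiction.
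\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
In this proof, $C_0$ denotes constants that depend only on $d$. The following bounds hold for $Z$, $W$ and $\cL$ at each $z$. All $z$-derivatives of $Z$ and $W$ are bounded in $L^2_x$. By Hardy's inequality, those of $W$ are $O(\eps)$ in $\dot H^{-1}_x$. Finally,
\begin{equation}\label{eq:dL}
\p_z^k\cL=\cO(\eps^2\rho^{-3})\nabla+\cO(\eps^2\rho^{-4}),\qquad k\geq1 .
\end{equation}

By Eq.~\eqref{eq:Bb} we have $P=\Box+\cL+K+K'$. Here $K$ is a first-order operator in $\p_z$ and $\eps\nabla$ with coefficients $\cO(1)$. The operator $K'$ is multiplication by a matrix $\cO(\eps^2\rho^{-3})$ that exchanges $x$- and $z$-components. We cut off $K$ and $K'$ for large $x$, which does not affect $Pb$. Then
\begin{equation}\label{eq:E2}
Z\Box c+\Box u+\cL u=g+f_1+S_1+f_2+S_2,\qquad S_2=-K'Zc .
\end{equation}
The term $S_1$ depends linearly on $c$, $\p_zc$, $u$, $\p_zu$ and $\nabla u$, through operators that are bounded into $L^2_x$ together with their $z$-derivatives. In the same sense, $c\mapsto S_2$ is bounded into $\dot H^{-1}_x$. Since $\cL Z=0$ and $S_2$ has only $z$-components,
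\begin{equation}\label{eq:E1}
\ip{Z\Box c+\Box u}Z=\ip{g+f+S_1}Z .
\end{equation}

\emph{Step 1: The energy inequality.}
For an ordered multi-index $I$ of length $k\leq m-1$, write $c_I=\p_z^Ic$ and $u_I=\p_z^Iu$. With norms taken at fixed time, set
\begin{gather*}
e_k^2=\|\p_z^{k+1}c\|^2+\|\p_z^{k+1}u\|^2+\|\nabla\p_z^ku\|^2,\qquad e_{<k}=\|c\|+\|u\|+\sum_{j<k}e_j,\\
R=\|\eps^2\rho^{-3}\p_z^ku\|+\sum_\Theta\|\ip{\Box\p_z^{k-1}u}{\Theta}\|,
\end{gather*}
where $\Theta$ runs through the components of $Z$ and $\p_zZ$. Note that $R\leq Ce_k$. The lower-order quantities are collected in
\[ l_k=\sup_te_{<k}+\sum_{j<k}\|\p_z^jg\|_{L^2}+\|f\|_* . \]

We apply $\p_z^I$ to Eq.~\eqref{eq:E1} and multiply by $\p_tc_I$. We also apply $\p_z^I$ to Eq.~\eqref{eq:E2} and pair with $\p_tu_I$. Then we add the results, integrate in $y$ and sum over $I$. Put $w_\alpha=Z\p_\alpha c_I+\p_\alpha u_I$. Both $Z\Box c_I+\Box u_I+\p^\alpha w_\alpha$ and $\p_tw_\alpha-\p_\alpha w_t$ are bounded in $L^2_x$ by $C_0|\p_zc_I|$. Hence, up to an error $C_0e_k^2$, the principal terms give the time derivative of
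\[ \frac12\sum_I\int\Big(\sum_\alpha\ip{w_\alpha}{w_\alpha}+\ip{\cL u_I}{u_I}\Big)dy . \]
Differentiating $\ip uW=0$ shows that $\ip{\p_\alpha u_I}W$ and $\eps^{-1}\ip{u_I}W$ are $O(e_{<k})$ in $L^2_y$. By Eq.~\eqref{eq:coer}, this energy is therefore comparable to $e_k^2$ with constants $C_0$, up to an error $Ce_{<k}^2$. The other terms are of three kinds.

(a) The terms $\p_z^I(g+f_1+S_1)$ and $\p_z^I\ip{g+f+S_1}Z$ are bounded in $L^2$ by $C_0(e_k+\|\p_z^kg\|)$, plus terms whose $L^2_t$ norm is at most $Cl_k$.

(b) The commutators with $Z$ are of lower order, except for $\ip{\Box\p_z^{k-1}u}{\p_zZ}$ and $\p_zZ\,\Box\p_z^{k-1}c$. By Eqs.~\eqref{eq:E1} and \eqref{eq:Z}, both are bounded by $CR$ plus lower-order terms.

(c) The term $G_I=\p_z^I(f_2+S_2)-[\p_z^I,\cL]u$ satisfies $\sup_t\|G_I\|_{L^2_y\dot H^{-1}_x}\leq Cl_k$. We write
\[ \ip{G_I}{\p_tu_I}=\p_t\ip{G_I}{u_I}-\ip{\p_tG_I}{u_I}. \]
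In the last term, $K'Z\p_tc_I$ contributes $C_0e_k^2$. The terms $\ip{(\p_z\cL)\p_z^ku}{u_I}$ contribute $CRe_k$, by Eq.~\eqref{eq:dL} and Hardy's inequality. The rest is controlled by $l_k$.

Gronwall's inequality now gives, for every $t_1$,
\begin{equation}\label{eq:energy}
\sup_{t\leq t_1}e_k\leq C_0\|\p_z^kg\|_{L^2}+C\big(\|R\|_{L^2(t\leq t_1)}+l_k\big).
\end{equation}
For $k=0$ there are no commutators, and $\|c\|+\|u\|$ is bounded by the time integral of $e_0$, so that $l_0$ may be replaced by $\|f\|_*$. Using $R\leq Ce_k$, Gronwall's inequality again, and induction on $k$, we obtain
\begin{equation}\label{eq:crude}
\sup_te_k\leq C\Big(\sum_{j\leq k}\|\p_z^jg\|_{L^2}+\|f\|_*\Big).
\end{equation}

This bounds all terms in $\|b\|_m$ with at most one $x$-derivative. The equation expresses $\rho^2\Delta_xb$ through $\rho^2\Box b$, the sources, and a first-order operator in $\p_z$ and $\rho\nabla$ with coefficients $\cO(1)$. The elliptic estimate
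\[ \|\rho^2\nabla^2w\|\lesssim\|\rho^2\Delta_xw\|+\|\rho\nabla w\|+\|w\| \]
and induction on the number of $x$-derivatives yield Eq.~\eqref{eq:lin1}.

\emph{Step 2: Decay near the instanton.}
From now on $k=m-1$, $l=l_k$, and $\mathbf e=\|e_k\|_{L^2_t}+\|\p_z^kg\|_{L^2}$. For $M\geq10$ let
\[ U=\eps^{-1}\|\p_z^ku\|_{L^2(t\leq-3/4,\ r\leq M\eps)} . \]
By Step 1, $Z\Box c_I+\Box u_I+\cL u_I$ is the sum of $G_I$ and a term of $L^2$ norm at most $C(\mathbf e+l)$.

Choose cutoffs $\varphi_\nu(z)$ of small diameter $\varsigma$ with $\sum\varphi_\nu^2=1$ for $t\leq-\frac34$, and freeze $q$ at a point of each support. The frozen quantities satisfy
\[ \|Z-Z_\nu\|_{L^2}+\|\cL-\cL_\nu\|_{\dot H^1\to\dot H^{-1}}+\eps^{-1}\|W-W_\nu\|_{\dot H^{-1}}\lesssim\varsigma . \]
We apply Lemma~\ref{lem:trap} to $(\varphi_\nu c_I,\varphi_\nu u_I)$. The term $(Z-Z_\nu)\Box(\varphi_\nu c_I)$ is written in divergence form and contributes to $\tilde g$ and $g_0$. The commutators with $\varphi_\nu$ go into $g_0$, which carries the factor $\lambda\simeq\eps$. Summing the squares over $\nu$, we find
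\[ U\leq C\big(\theta+C_{\theta,M}\,\varsigma+C_{\theta,M,\varsigma}\,\eps\big)\mathbf e+C_{\theta,M,\varsigma}\,l . \]
We choose first $\theta$, then $\varsigma$, then $\eps$. Thus, for any $\theta'>0$ and sufficiently small $\eps$,
\begin{equation}\label{eq:U}
U\leq\theta'\mathbf e+C_{\theta',M}\,l .
\end{equation}

\emph{Step 3: The top order.}
By Hardy's inequality, the first term of $R$ is at most $U+CM^{-2}\mathbf e$ in $L^2(t\leq-1)$. In the second term, replacing $\Theta$ by $\Theta_M=\zeta(x/M\eps)\Theta$ costs $CM^{-1}\mathbf e$. Replacing $\Theta_M$ by $\Theta'=\Theta_M-\ip{\Theta_M}ZW$, which is orthogonal to $Z$, costs $Cl$.

Let $|I'|=k-1$ and $v=\ip{u_{I'}}{\Theta'}$. Then $\Box v=\ip{\Box u_{I'}}{\Theta'}+O(l)$ in $L^2$. Pairing $\p_z^{I'}$ of Eq.~\eqref{eq:E2} with $\Theta'$ gives
\[ \Box v=\eps^{-1}v'+O(l),\qquad v'=\eps\ip{G_{I'}-\cL u_{I'}}{\Theta'} . \]
The function $\Theta'$ is supported in $r\leq M\eps$, and its $z$-derivatives are $O_M(\eps^{-1})$ in $\dot H^1_x$. Hence
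\[ \|v'\|+\|\p_zv'\|\leq C_M(\mathbf e+l),\qquad \|\p_zv\|_{L^2(t\leq-3/4)}\leq C_M\,\eps\,(U+l). \]
We multiply the equation for $v$ by $\Box v$ and a cutoff in time, and integrate by parts once. This yields
\[ \|\Box v\|^2_{L^2(t\leq-1)}\leq C_M(U+l)(\mathbf e+l). \]

Taking $M$ large and then $\theta'$ small in Eq.~\eqref{eq:U}, we conclude that $\|R\|_{L^2(t\leq-1)}\leq\theta''\mathbf e+C_{\theta''}l$ for any prescribed $\theta''>0$. By Eq.~\eqref{eq:crude}, $\mathbf e\leq C(\|\p_z^kg\|+l)$ and $l\leq C(\|g\|_{m-2}+\|f\|_*)$. For small $\theta''$, Eq.~\eqref{eq:energy} therefore implies Eq.~\eqref{eq:lin2}.
\end{proof}

\section{Passage from one scale to the next}\label{sec:it}

\noindent Let
\[ \Omega=\{-4<t<-2,\ |x|<10|t|,\ |y|<10|t|\},\qquad \eta=\eps^{3.8}. \]
Fix a cutoff $\vartheta(t)$ that equals $1$ for $t\leq-\frac72$ and $0$ for $t\geq-3$. \emph{Rescaling by $\Lambda$} means $A\mapsto\Lambda^{-1}A(\cdot/\Lambda)$. It acts on the moduli by $q\mapsto\Lambda q(\cdot/\Lambda)$, and on $c$ and $\phi$ in the same way.

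\begin{definition}
A smooth solution $A$ of Eq.~\eqref{eq:YM} on $\overline\Omega$ is \emph{$(\eps,H)$-prepared} if, with $B=B[q_{\eps,H}]$, $a=A-B$ and $h=D_B\cdot a$,
\[ \|a\|_{m,\Omega}<\eta,\qquad \|D_B(\vartheta h)\|_{*,\Omega}<\eps^{3.9}. \]
\end{definition}

\begin{prop}\label{prop:step}
There are $m$ and $\Lambda=2^J$ such that the following holds for sufficiently small $\eps$. Let $A$ be $(\eps,H)$-prepared, where the three singular values of $H$ lie in $[\frac12\eps^{5/3},2\eps^{5/3}]$. Then $A$ extends, up to gauge, to a smooth solution on the region $-4<t<-\Lambda^{-1}$, $|x|,|y|<2|t|$. In this region
\begin{equation}\label{eq:Fstep}
|F|=\frac{2\sqrt6\,|q_{\eps,H}|^2}{(r^2+|q_{\eps,H}|^2)^2}+O(\eps^{-1}).
\end{equation}
After rescaling by $\Lambda$, a Poincar\'e transformation and a gauge transformation, the solution is $(\eps',H')$-prepared, where
\begin{equation}\label{eq:rec}
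\eps'=\eps\big(1-\tfrac34\eps^2\log\Lambda\big)+O(\eta),\qquad H'=\big(1-\tfrac54\eps^2\log\Lambda\big)H+O(\eta).
\end{equation}
The Poincar\'e transformation is the product of one that is $O(\eta)$-close to the identity and one that acts only on $z$. The latter has linear part $1+O(\eta/\eps)$ and translation part $O(\eta/\eps^{5/3})$.
\end{prop}

We prove this in the next three subsections. The integer $J$ is fixed before $\eps$ is taken small. The backgrounds rescaled by $2^j$, $j\leq J$, are then admissible with constants independent of $J$.

\subsection{Continuation of the solution}
We impose the gauge $D_B\cdot a=\vartheta h$. The reduced equation $E(A)=D_A(D_B\cdot a-\vartheta h)$ has the form
\begin{equation}\label{eq:red}
Pa=f(a):=-E(B)-D_B(\vartheta h)+\cN(a),
\end{equation}
where $\cN(a)$ is a sum of terms $a\,D_Ba$, $a^3$ and $a\,\vartheta h$. By Eq.~\eqref{eq:sob}, on a ball of radius $O(\eta)$ for $\|\cdot\|_m$, the map $\cN$ is $O(\eta^2\eps^{-3})$ in $\|\cdot\|_{m-1}$ and has Lipschitz constant $O(\eta\eps^{-3})=O(\eps^{0.8})$. By Lemma~\ref{lem:err},
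\begin{equation}\label{eq:fsmall}
\|f(a)\|_*=O(\eps^{3.9})=o(\eta).
\end{equation}

Let $\psi(t)$ vanish near $t\leq-4$ and equal $1$ for $t\geq-\frac72$. Let $\chi(x,y)$ be a product cutoff that equals $1$ for $|x|,|y|\leq25$ and is supported in $|x|,|y|\leq29$. We solve
\begin{equation}\label{eq:cut}
Pb=\chi[P,\psi]a+\chi\psi f\big(b+(1-\psi)a\big),\qquad b=0\ \text{ for }t\leq-4 .
\end{equation}
Only values of $a$ in $\Omega$ enter here. By Eq.~\eqref{eq:lin1} and the contraction principle, there is a solution with $\|b\|_m\leq C\eta$. For fixed $\eps$, Eq.~\eqref{eq:cut} is a semilinear wave system and $b$ is $C^1$, so $b$ is smooth.

In the domain of dependence
\[ \cD=\{-4<t<-\tfrac12,\ |x|<21-t,\ |y|<21-t\}, \]
the form $b+(1-\psi)a$ solves Eq.~\eqref{eq:red} and agrees with $a$ for $t\leq-\frac72$. We denote it by $a$ again. Since $D_A\cdot E(A)=0$, the function $D_B\cdot a-\vartheta h$ solves a homogeneous covariant wave equation. It vanishes initially, hence in all of $\cD$. Thus $B+a$ solves Eq.~\eqref{eq:YM} in $\cD$, and $D_B\cdot a=0$ for $t\geq-3$.

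The region $\cD$ contains the closure of $\frac12\Omega$. We rescale by $2$ and repeat the construction, now with $h=0$, for a total of $J$ steps. In these later steps the new solution agrees with the old one on the overlap. Eq.~\eqref{eq:fsmall} persists, with a constant that depends on $J$. Eq.~\eqref{eq:Fstep} follows from Eqs.~\eqref{eq:Bb} and \eqref{eq:sob}.

\subsection{Decay modulo the neutral modes}
The set $\Omega'=2\cD\cap\{t>-6\}$ is a neighborhood of $\overline\Omega$.

\begin{lem}\label{lem:improve}
There are $m$ and $C_1$ with the following property. For every $J\geq3$ and all sufficiently small $\eps$ there is an affine map $\phi$, with coefficients bounded by $C_1\eta$, such that after rescaling by $2^J$
\[ \|a-\delta[\phi]\|_{m,\Omega'}\leq C_12^{-J}\eta . \]
\end{lem}

\begin{proof}
We argue by contradiction and consider a sequence of solutions with $\eps\to0$. The constants $C$ below do not depend on $J$.

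\emph{The limit problem.}
Write $a/\eta=Zc+u$. By Eq.~\eqref{eq:lin1}, on each of the regions $2^{-j}\Omega$, $1\leq j\leq J$, and across their interfaces, $c$ is bounded in $H^m$ and $\p_z^ku$, $\nabla\p_z^{k-1}u$ are bounded in $L^2$ for $k\leq m$. Along a subsequence, $c\to c_\infty$ and $u\to u_\infty$ strongly in $L^2$.

Away from $x=0$ we have $Zc\to0$, and $B$ converges to the flat connection $\Im(x\,d\bar x)/r^2$. By Eq.~\eqref{eq:fsmall}, the form $\bar xu_\infty x/r^2$ solves the free wave equation on $\R^{1,d}$ for $x\neq0$. It belongs to $H^1$ by Hardy's inequality, and $\{x=0\}$ has zero capacity. So it solves the wave equation everywhere. The bounds on its $z$-derivatives and the equation then bound it in $H^m_{\mathrm{loc}}(\frac12\Omega)$.

To identify $c_\infty$, let $\varphi(z)$ be an $\Hq^2$-valued test function. We pair $P(a/\eta)=f/\eta$ with $\zeta(2^Jx)\delta[\varphi]$ in the Lorentzian inner product, for which $P$ is symmetric. The right-hand side tends to zero, because $\|f/\eta\|_*\to0$ and both $\delta[\varphi]$ and $\rho^{-1}(\delta[\varphi]-Z\varphi)$ are bounded in $L^2$. By Lemma~\ref{lem:delta} and the bound on $u/\rho$ in $L^2$, the left-hand side is $\int\ip{Zc}{Z\Box\varphi}\,dz+o(1)$. In view of Eq.~\eqref{eq:Z}, we conclude that $\Box c_\infty=0$.

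Both free waves are determined in the regions $2^{-j}\Omega$, $j\geq2$, by their data at $t=-\frac32$. They extend to the origin with $C^2$ bounds independent of $J$. Let $\phi_\infty$ be the first-order Taylor polynomial of $c_\infty$ at $z=0$, so that
\[ |u_\infty|\leq C,\qquad |c_\infty-\phi_\infty|\leq C|z|^2 . \]
Let $b_j$ be $a/\eta-\delta[\phi_\infty]$, rescaled by $2^j$. The scaling of $u$ and $c$, together with Lemma~\ref{lem:delta}, gives
\begin{equation}\label{eq:weak}
\|b_j\|_{0,\Omega}\leq C2^{-j}+o(1),\qquad 2\leq j\leq J .
\end{equation}

\emph{The higher norms.}
Since $\Box\phi_\infty=0$, Lemma~\ref{lem:delta} and Eq.~\eqref{eq:fsmall} show that $\|Pb_j\|_*=o(1)$. In $\cD$, the form $\psi b_j$ agrees with the solution of a cut-off linear problem as in Eq.~\eqref{eq:cut}, with $g=\chi[P,\psi]b_j$ and $\|f\|_*=o(1)$. Note that $[P,\psi]=2\psi'D_t+\psi''$.

Set $T_j=\|\p_z^mb_j\|_{L^2(\Omega)}$ and $M_j=\|b_j\|_{m,\Omega}$. Rescaling by $2$ multiplies the $L^2$ norm of $\p_z^mb$ by $2^{(d-1)/2-m}$. Proposition~\ref{prop:lin} therefore gives
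\begin{align*}
T_{j+1}&\leq C_0'\,2^{-m}\,T_j+C\|b_j\|_{m-1,\Omega}+o(1),\\
M_{j+1}\leq\|b_{j+1}\|_{m,\Omega'}&\leq C'T_j+C\|b_j\|_{m-1,\Omega}+o(1),
\end{align*}
where $C_0'$ depends only on $d$. We now fix $m$ so that $C_0'2^{-m}\leq\frac18$, and we interpolate, $\|b_j\|_{m-1,\Omega}\leq\theta M_j+C_\theta\|b_j\|_{0,\Omega}$. For small $\theta$, the quantity $Q_j=T_j+M_j/(8C')$ satisfies
\[ Q_{j+1}\leq\tfrac14Q_j+C\|b_j\|_{0,\Omega}+o(1). \]
With $Q_2\leq C$ and Eq.~\eqref{eq:weak}, this yields $\|b_J\|_{m,\Omega'}\leq C2^{-J}+o(1)$. For $C_1$ large and $\phi=\eta\phi_\infty$ we obtain a contradiction.
\end{proof}

\subsection{Removal of the neutral modes}
We now work in the variables rescaled by $\Lambda=2^J$, and we write $\phi=(X,p)$. Implicit constants may depend on $J$. The rescaled modulus is
\[ q=q_{\eps_1,H_1}+\cO(\eps^5),\quad \eps_1=\eps(1-\tfrac34\eps^2\log\Lambda),\quad H_1=(1-\tfrac54\eps^2\log\Lambda)H . \]

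First we bring $q+p$ back to the form \eqref{eq:q}. Consider the affine map $L=-\eps_1t+H_1y+p$. The matrix $\p^\alpha L\otimes\p_\alpha L$ has a simple negative eigenvalue, separated from the others by a gap $\simeq\eps^2$. The corresponding unit eigenvector is $k=1+O(\eta/\eps)$. The gradient of $\Re(\bar kL)$ is timelike and is Minkowski-orthogonal to the gradients of the components of $\Im(\bar kL)$. So a boost of size $O(\eta/\eps)$ turns the linear part of $\bar kL$ into $-\eps't+H'y$, with $\eps'$ and $H'$ as in Eq.~\eqref{eq:rec}.

This linear map is onto, and its singular values are $\gtrsim\eps^{5/3}$. It is here that we use $n\geq3$. Hence a translation of size $O(\eta/\eps^{5/3})$ removes the constant term. These changes alter the logarithmic terms in Eq.~\eqref{eq:q} only by $\cO(\eps^5)$. We may therefore add a function $\cO(\eps^5)$ to $p$ so that $\bar k(q+p)=q_{\eps',H'}$ holds exactly in the new $z$-coordinates. This changes $\delta[\phi]$ by $o(\eta)$ in $\|\cdot\|_m$.

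Next, let $\Psi_s$ be the flow of the Killing field $V$ associated with $X$, and set $B_s=\Psi_s^*B[q+sp]$. By the definition of $\delta$,
\[ \p_sB_s=\Psi_s^*\delta_s[\phi]+D_{B_s}\chi_s , \]
where $\delta_s$ is formed with the modulus $q+sp$, and $\chi_s=\cO(\eta/\eps)$. Define gauge transformations by $g_s^{-1}\p_sg_s=\chi_s$ and $g_0=1$. Then the $s$-derivative of the transformed connection $g_s\cdot B_s$ is $g_s(\Psi_s^*\delta_s[\phi])g_s^{-1}$. This expression is $\cO(\eta\eps\rho^{-3})$, and another $s$-derivative gains a factor $\eta/\eps$. Consequently,
\[ B':=g_1\cdot B_1=B+\delta[\phi]+\cO(\eta^2\rho^{-3}). \]
By Lemma~\ref{lem:improve}, the form $a'=A-B'$ satisfies $\|a'\|_{m,\Omega'}\leq(C_12^{-J}+o(1))\eta$.

Since $D_B\cdot a=0$ in $\Omega'$, Lemma~\ref{lem:delta} gives
\[ h':=D_{B'}\cdot a'=\cO(\eta\eps\rho^{-2})+[(B'-B)^\mu,a'_\mu]. \]
Finally we undo $g_1$ and $\Psi_1$ and pass to the new $z$-coordinates. Then $B'$ becomes $B[q_{\eps',H'}]$. The gauge transformation is $1+\cO(\eta/\eps)$, and $x$ moves by $O(\eta)=o(\eps)$. So the norms $\|\cdot\|_m$ change by at most a constant factor $C_2$ that does not depend on $J$. We fix $J$ with $C_1C_22^{-J}<\frac12$. Then $\|a'\|_{m,\Omega}<(\eps')^{3.8}$ for small $\eps$. By Eqs.~\eqref{eq:Dh} and \eqref{eq:sob},
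\[ \|D_{B'}(\vartheta h')\|_{*,\Omega}\lesssim\eta\eps^{1-\kappa}+\eta^2\eps^{-3}=o(\eps^{3.9}). \]
This proves Proposition~\ref{prop:step}.\qed

\subsection{The open set of data}
We still have to show that prepared solutions exist. The difficulty is the Gauss law.

\begin{lem}\label{lem:init}
For sufficiently small $\eps$ and $|H|\leq2\eps^{5/3}$, there is a smooth solution of Eq.~\eqref{eq:YM} on $\{-6\leq t\leq-1,\ |x|,|y|\leq70\}$ that is $(\eps,H)$-prepared.
\end{lem}

\begin{proof}
We start from $B=B[q_{\eps,H}]$ and switch off its error by means of a conserved current. Let $\psi(t)$ vanish near $t=-7$ and equal $1$ for $t\geq-6$. For $A=B+a$, define $j=j(a)$ by
\[ \p_{y^1}j+[A_{y^1},j]=-\psi'E(B)_t-(1-\psi)[a^\mu,E(B)_\mu],\qquad j|_{y^1=0}=0 . \]
Since $D_B\cdot E(B)=0$, the current $\mathcal J=(1-\psi)E(B)+j\,dy^1$ satisfies $D_A\cdot\mathcal J=0$. It vanishes for $t\geq-6$.

By Lemma~\ref{lem:err}, $\|E(B)_t\|_{m-1}\lesssim\eps^{4-\kappa}$ and $E(B)=\cO(\eps)$. For $\|a\|_m\leq\eta$, multiplication by $A_{y^1}$ is small on $\|\cdot\|_{m-1}$, by Eqs.~\eqref{eq:Bb} and \eqref{eq:sob}. A Neumann series shows that $\|j(a)\|_{m-1}\lesssim\eps^{4-\kappa}$ and that $j$ has Lipschitz constant $o(1)$.

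Let $\chi=1$ for $|x|,|y|\leq80$, with support in $|x|,|y|\leq90$. By Eq.~\eqref{eq:lin1} and the contraction principle,
\[ Pa=\chi\big(-\psi E(B)+j(a)\,dy^1+\cN(a)\big) \]
has a solution that vanishes near $t=-7$ and satisfies $\|a\|_m\lesssim\eps^{4-\kappa}=o(\eta)$. Here $\cN$ is formed with $h=0$. The solution is smooth, because at each time $j$ is a tame map of order zero in $a$.

Where $\chi=1$, the equation says $E(A)=D_A(D_B\cdot a)+\mathcal J$. Taking the divergence shows that $D_B\cdot a$ solves a homogeneous covariant wave equation, so it vanishes in the domain of dependence. Thus $E(A)=0$ and $h=0$ in the stated region.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eps_0$ be small, and let $H_0$ have three singular values equal to $\eps_0^{5/3}$. Take the data at $t=-5$ of the solution from Lemma~\ref{lem:init}, and cut them off outside the ball of radius $60$. The resulting error in the Gauss law is compactly supported outside that ball. We remove it by adding a radial electric field, obtained by integrating covariantly outward along rays. This field is $O(|(y,x)|^{1-d})$, so the data are smooth and have finite energy.

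The ball determines the solution in $\overline\Omega$, and being prepared is an open condition in $C^{m+2}(\overline\Omega)$. By continuous dependence, all smooth data that satisfy the Gauss law and lie in a small $H^s$-neighborhood $\mathcal U$ give $(\eps_0,H_0)$-prepared solutions in a suitable gauge.

We iterate Proposition~\ref{prop:step}. As long as its hypothesis holds, Eq.~\eqref{eq:rec} gives
\[ \eps_{k+1}^{-2}=\eps_k^{-2}+\tfrac32\log\Lambda+O(\eps_k^{0.8}),\qquad \frac{H_{k+1}}{\eps_{k+1}^{5/3}}=\frac{H_k}{\eps_k^{5/3}}+O(\eps_k^{32/15}). \]
In the second relation the terms of order $\eps_k^2$ cancel, because $\frac54=\frac53\cdot\frac34$. The first relation implies $\sum_{l\geq k}\eps_l^\gamma\lesssim\eps_k^{\gamma-2}$ for every $\gamma>2$. Hence the total change of $H_k/\eps_k^{5/3}$ is $O(\eps_0^{2/15})$, and the hypothesis on the singular values persists. The iteration therefore never stops, and
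\begin{equation}\label{eq:epsk}
\eps_k^2=\frac{2+o(1)}{3k\log\Lambda}.
\end{equation}

The Poincar\'e transformations are summable, so the inertial frames converge. Compare the $k$-th frame with the limiting one on bounded sets, in units of $\Lambda^{-k}$. The $z$-coordinates differ by $O(\eps_k^{0.8})$. The $x$-coordinates differ by $O(\sum_{l\geq k}\eps_l^{3.8})=O(\eps_k^{1.8})=o(\eps_k)$.

It follows that the regions from Proposition~\ref{prop:step}, together with the initial piece, cover the backward lightcone of the limiting origin, apart from its vertex. By uniqueness, the solutions on these regions patch together to a smooth solution. In the $k$-th region we have $|t|\simeq\Lambda^{-k}$, and the instanton in Eq.~\eqref{eq:Fstep} has size $(1+o(1))\eps_k|t|$. By Eq.~\eqref{eq:epsk} this equals $(1+o(1))\lambda(t)$, and Eq.~\eqref{eq:main} follows. The curvature is gauge covariant and unbounded near the origin, so no smooth solution with these data extends to that point.
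\end{proof}

\section{Appendix}

\subsection{Computation of the force}
We prove Lemma~\ref{lem:N} by means of conservation laws. In this way only the far field \eqref{eq:far} of the corrector enters.

Take $G=-b\,e_0\otimes e_0$ and $q=q_0+v$ with $v$ fixed, and abbreviate $N=N(q,-e_0\otimes e_0)$. We regard $\bA+\ba$ as a connection in the variables $(q_0,x)$, with inverse metric $-b\,\p_0^2+\p_x^2$. Its stress tensor
\[ T^\mu{}_\nu=F^{\mu\iota}\cdot F_{\nu\iota}-\tfrac14\delta^\mu_\nu\,F^{\iota\iota'}\cdot F_{\iota\iota'} \]
satisfies
\begin{equation}\label{eq:noether}
\p_\mu(T^\mu{}_\nu K^\nu)=-K^\nu F_{\nu\iota}\cdot(\bE^G)^\iota
\end{equation}
for every Killing field $K$. Both sides are polynomials in $b$. We integrate over $r\leq R$ and take the coefficient of $b^2$.

We use the field $K=\p_0$ and the rotations $K_a:x\mapsto xe_a$, $a=1,2,3$. By the invariance of $\bA$ under $(x,q)\mapsto(xk,qk)$, the $x$-components of $\iota_K\bF$ are $Z(0,p)$, with $p=1$ and $p=-qe_a$, respectively. Since $\bE^G=O(b^2)$, the right-hand side of Eq.~\eqref{eq:noether} contributes $4\pi^2N\cdot p+o(1)$ as $R\to\infty$.

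In the singular gauge $\mathbf m=-b\,\omega$, and $d\omega=-\omega\wedge\omega$. Therefore the part $F^{(1)}$ of the curvature that is linear in $b$ satisfies
\[ F^{(1)}_{ij}=\tfrac12(\omega\wedge\omega)_{ij}+O(r^{-4+\kappa}),\qquad F^{(1)}_{0j}=O(r^{-3+\kappa}). \]
The form $\omega\wedge\omega$ has no radial component, and $(\omega\wedge\omega)(K_a,K_{a'})=[e_a,e_{a'}]$. It follows that in both cases the flux through $r=R$ tends to zero. Thus
\begin{equation}\label{eq:Nflux}
4\pi^2N\cdot p=\lim_{R\to\infty}\p_0\int_{r\leq R}\big(T^0{}_\nu K^\nu\big)^{(2)}dx ,
\end{equation}
where the superscript denotes the coefficient of $b^2$.

\subsection{The energy}
We have $T^0{}_0=-\frac b2\sum_j|F_{0j}|^2-\frac12\sum_{i<j}|F_{ij}|^2$. At order $b^2$, the only term that is not integrable is
\[ -\tfrac18|\omega\wedge\omega|^2=-\tfrac32r^{-4}. \]
The integral in Eq.~\eqref{eq:Nflux} therefore equals $-3\pi^2\log(R/|q|)+I(q)+o(1)$, and this expansion may be differentiated in $q$. The function $I$ is smooth, homogeneous of degree $0$, and invariant under rotations of $v$. Hence $\p_0I=O(|v|^2/q_0^3)$, and
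\begin{equation}\label{eq:Nre}
\Re N=\frac3{4q_0}+O\Big(\frac{|v|^2}{q_0^3}\Big).
\end{equation}
For $v=0$ this is the law $\lambda\ddot\lambda=\frac34\dot\lambda^4$ of \cite{BOS}.

\subsection{The angular momentum}
We have $T^0{}_\nu K_a^\nu=-b\sum_jF_{0j}\cdot F(K_a,\p_j)$. By Eq.~\eqref{eq:sing},
\[ \bF(\p_0,K_{a'})=r^{-2}\big(2q_0e_{a'}+[v,e_{a'}]\big)+O(r^{-4}). \]
The vectors $K_{a'}$ are orthogonal and have length $r$. So at order $b^2$ the only term that is not integrable is
\[ -\frac1{2r^4}\sum_{a'}\big(2q_0e_{a'}+[v,e_{a'}]\big)\cdot[e_a,e_{a'}]=-\frac{4v_a}{r^4}. \]
The integral in Eq.~\eqref{eq:Nflux} equals $-8\pi^2v_a\log(R/|q|)+I_a(q)+o(1)$. The vector $(I_a)$ is smooth, homogeneous of degree $1$, and equivariant under rotations of $v$. Thus it is a constant multiple of $v$ up to $O(|v|^2/q_0)$, and $\p_0I_a=O(|v|^2/q_0^2)$. Since $N\cdot(qe_a)=(\bar qN)\cdot e_a$, we obtain
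\[ \Im(\bar qN)=-\frac{2v}{q_0}+O\Big(\frac{|v|^2}{q_0^2}\Big). \]
Together with Eq.~\eqref{eq:Nre}, this gives
\[ q_0\Im N=\Big(\frac34-2\Big)\frac v{q_0}+O\Big(\frac{|v|^2}{q_0^2}\Big), \]
which completes the proof of Lemma~\ref{lem:N}.\qed

\begin{thebibliography}{99}

\bibitem{AHS} M.~F. Atiyah, N.~J. Hitchin, and I.~M. Singer. Self-duality in four-dimensional Riemannian geometry. \emph{Proc. Roy. Soc. London Ser. A} 362, 1978.

\bibitem{BPST} A.~A. Belavin, A.~M. Polyakov, A.~S. Schwartz, and Yu.~S. Tyupkin. Pseudoparticle solutions of the Yang-Mills equations. \emph{Phys. Lett. B} 59, 1975.

\bibitem{B02} P. Bizo\'n. Formation of singularities in Yang-Mills equations. \emph{Acta Phys. Polon. B} 33, 2002.

\bibitem{BB} P. Bizo\'n and P. Biernat. Generic self-similar blowup for equivariant wave maps and Yang-Mills fields in higher dimensions. \emph{Comm. Math. Phys.} 338, 2015.

\bibitem{BGW} P. Bizo\'n, I. Glogi\'c, and A. Wasserman. Three self-similar solutions of Yang-Mills equations in high odd dimensions. arXiv:2602.00345.

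\bibitem{BOS} P. Bizo\'n, Yu.~N. Ovchinnikov, and I.~M. Sigal. Collapse of an instanton. \emph{Nonlinearity} 17, 2004.

\bibitem{CST} T. Cazenave, J. Shatah, and A.~S. Tahvildar-Zadeh. Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang-Mills fields. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 68, 1998.

\bibitem{Col} C. Collot. Type II blow up manifolds for the energy supercritical wave equation. arXiv:1407.4525.

\bibitem{CMR} C. Collot, F. Merle, and P. Rapha\"el. On strongly anisotropic type II blow up. arXiv:1709.04941.

\bibitem{CDGH} O. Costin, R. Donninger, I. Glogi\'c, and M. Huang. On the stability of self-similar solutions to nonlinear wave equations. \emph{Comm. Math. Phys.} 343, 2016.

\bibitem{dPMWZ} M. del Pino, M. Musso, J. Wei, and Y. Zhou. Collapsing-tube type II blow-up for the energy-supercritical heat equation. arXiv:2607.16733.

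\bibitem{Don14} R. Donninger. Stable self-similar blowup in energy supercritical Yang-Mills theory. \emph{Math. Z.} 278, 2014.

\bibitem{DM} R. Donninger and F. Moscatelli. Blowup stability of wave maps without symmetry. arXiv:2601.19516.

\bibitem{DO} R. Donninger and M. Ostermann. A globally stable self-similar blowup profile in energy supercritical Yang-Mills theory. \emph{Comm. Partial Differential Equations} 48, 2023.

\bibitem{DHKM} N. Dorey, T.~J. Hollowood, V.~V. Khoze, and M.~P. Mattis. The calculus of many instantons. \emph{Phys. Rep.} 371, 2002.

\bibitem{EM} D.~M. Eardley and V. Moncrief. The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space I, II. \emph{Comm. Math. Phys.} 83, 1982.

\bibitem{G22} I. Glogi\'c. Stable blowup for the supercritical hyperbolic Yang-Mills equations. \emph{Adv. Math.} 408, 2022.

\bibitem{G24} I. Glogi\'c. Global-in-space stability of singularity formation for Yang-Mills fields in higher dimensions. \emph{J. Differential Equations}, 2024.

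\bibitem{KST} J. Krieger, W. Schlag, and D. Tataru. Renormalization and blow up for the critical Yang-Mills problem. \emph{Adv. Math.} 221, 2009.

\bibitem{Man} N.~S. Manton. A remark on the scattering of BPS monopoles. \emph{Phys. Lett. B} 110, 1982.

\bibitem{OT} S.-J. Oh and D. Tataru. The threshold conjecture for the energy critical hyperbolic Yang-Mills equation. \emph{Ann. of Math.} 194, 2021.

\bibitem{RR} P. Rapha\"el and I. Rodnianski. Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang-Mills problems. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 115, 2012.

\bibitem{RS} I. Rodnianski and J. Sterbenz. On the formation of singularities in the critical $O(3)$ $\sigma$-model. \emph{Ann. of Math.} 172, 2010.

\bibitem{Sp} J.~M. Speight. The adiabatic limit of wave map flow on a two torus. arXiv:1207.4367.

\bibitem{St} D. Stuart. The geodesic approximation for the Yang-Mills-Higgs equations. \emph{Comm. Math. Phys.} 166, 1994.

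\end{thebibliography}

\end{document}
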